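\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{\textbf{Doubly nonlinear diffusion with measure data\\[1mm] and the entire solutions of the Fisher-KPP problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A nonnegative solution of the heat equation or of the porous medium equation is determined by its initial trace, which is a measure. For the $p$-Laplacian and for the doubly nonlinear equation $\partial_tu=\Delta_pu^m$, traces and existence have long been understood, but uniqueness was known only for special data, such as functions and Dirac masses. We prove uniqueness for every finite nonnegative measure, in every dimension and in the whole range $m(p-1)>1-p/N$ in which Barenblatt solutions exist. For the $p$-Laplacian with $p>2$ no condition on the mass or on the growth is needed, and this completes the Widder theory of DiBenedetto and Herrero. We then classify the entire solutions with finite population of the Fisher-KPP equation with ``slow'' doubly nonlinear diffusion: there is exactly one for each finite measure. In the ``pseudo-linear'' case there is only the trivial one.
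\end{abstract}

\section{Introduction}
This paper deals with two related problems. The first is to find the solutions, defined for all times, of the reaction-diffusion equation
\begin{equation}\label{KPP}
\partial_tu=\Delta_pu^m+f(u)\quad\text{in }\RR^N\times\RR .
\end{equation}
The second, on which the first depends, is the uniqueness of the nonnegative solution of
\begin{equation}\label{DNL}
\partial_tu=\Delta_pu^m\quad\text{in }\RR^N\times(0,\infty)
\end{equation}
whose initial datum is a given measure. Here $N\ge1$, $m>0$, $p>1$, and $\Delta_pu^m=\dv A(\nabla u^m)$ with $A(\xi)=|\xi|^{p-2}\xi$. We write $p'=p/(p-1)$ and
\[
\gamma:=m(p-1)-1,\qquad \alpha:=\frac1{\gamma+p/N}.
\]
As in Audrito and V\'azquez \cite{AV}, the diffusion is called slow, pseudo-linear or fast according to whether $\gamma$ is positive, zero or negative. We always assume
\begin{equation}\label{range}
\gamma>-p/N .
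\end{equation}
Then $\alpha>0$ and $\alpha\gamma<1$. The reaction is of Fisher-KPP type, normalized by $f'(0)=1$:
\begin{equation}\label{f}
\begin{cases}
f\in C^1([0,1])\text{ is concave},\quad f(0)=f(1)=0,\quad f'(0)=1,\\
f(u)\ge u-Cu^{1+\vartheta}\ \text{ for some }C,\vartheta>0.
\end{cases}
\end{equation}
In particular $0<f(u)\le u$ in $(0,1)$. The model case is $f(u)=u(1-u)$.

\subsection{The Fisher-KPP model and its entire solutions}
Equation \eqref{KPP} with $m=1$ and $p=2$ was introduced in \cite{F,KPP} to describe the invasion of a habitat. For $\gamma\ge0$, it was shown in \cite{AV} that compactly supported data invade $\RR^N$ with the minimal speed $c_*(m,p)$ of the travelling waves. For $\gamma>0$ and $p\ge2$, Du, G\'arriz and Quir\'os \cite{DGQ} found the logarithmic correction of the position of the front.

These results describe how an invasion ends. One can also ask how it begins, that is, what the entire solutions are and which information at $t=-\infty$ determines them. While the population is small, $f(u)$ is close to $u$. For $\gamma>0$ the substitution
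\[
u(x,t)=e^tw(x,\tau),\qquad \tau=e^{\gamma t}/\gamma,
\]
which is used in \cite{AV} to build sub-solutions, turns $\partial_tu=\Delta_pu^m+u$ into \eqref{DNL}. It sends $t=-\infty$ to $\tau=0$. So the question leads to the Cauchy problem for \eqref{DNL} with a measure as initial datum.

\subsection{Results for linear diffusion}
Widder's theorem \cite{W} states that every nonnegative solution of the heat equation in a strip has a measure as initial trace, and that the trace determines the solution. For the classical Fisher-KPP equation, Hamel and Nadirashvili \cite{HN} constructed a family of entire solutions indexed by measures. Their measures describe a mixture of travelling waves that arrive from infinity. See \cite{GWZ} for recent work on their classification conjecture.

\subsection{Nonlinear diffusion}
\paragraph{The Porous Medium case.} For $p=2$ the Widder theory is complete. Traces were obtained by Aronson and Caffarelli \cite{AC}, and existence by B\'enilan, Crandall and Pierre \cite{BCP}. Uniqueness was proved by Pierre \cite{P} for finite measures and by Dahlberg and Kenig \cite{DK} in general. These uniqueness proofs use duality and Newtonian potentials, and so they depend on the linearity of $\Delta$.

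\paragraph{The $\boldsymbol p$\,-Laplacian case.} For $m=1$ and $p>2$, DiBenedetto and Herrero proved the following result; see also \cite[Chapter XI]{DB}.

\begin{thm}[\cite{DH1}]\label{DH}
Let $m=1$ and $p>2$. Every nonnegative weak solution of \eqref{DNL} in $\RR^N\times(0,T)$ has an initial trace $\mu$, a Radon measure with
\begin{equation}\label{growth}
\sup_{R\ge1}R^{-N-\frac p{p-2}}\mu(B_R)<\infty .
\end{equation}
Every such measure is the trace of a nonnegative solution in some strip. If $u$ and $v$ are nonnegative solutions and $u(t)-v(t)\to0$ in $L^1_{loc}(\RR^N)$ as $t\to0$, then $u\equiv v$.
\end{thm}

The last statement gives uniqueness when the trace is a function taken in $L^1_{loc}$. It does not settle the case of a singular measure, since two solutions with the same trace are only known to be close in the weak sense. Kamin and V\'azquez \cite{KV} proved uniqueness for a Dirac mass. Traces and existence were studied in \cite{DH2} for $p<2$ and in \cite{I} for the doubly nonlinear equation. To our knowledge, uniqueness for a general measure in several dimensions has remained open for every $p\ne2$.

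\section{Doubly nonlinear diffusion. Preliminaries and main results}\label{prel}
Integrals in $x$ are taken over $\RR^N$ unless we say otherwise. Measures are nonnegative. Narrow convergence means convergence against bounded continuous functions.

\paragraph{Barenblatt solutions.} Condition \eqref{range} is the range in which \eqref{DNL} has self-similar solutions $B_M=t^{-\alpha}F_M(xt^{-\alpha/N})$ with initial datum $M\delta_0$; see \cite{V}. They have compact support if $\gamma>0$ and are positive otherwise.

\paragraph{Existence, regularity and comparison.} A \emph{local solution} is a continuous function $u\ge0$, with $u^m$ and $\nabla u^m$ in $L^p_{loc}$, that satisfies the equation in distributions. We use the following standard facts about integrable data; see \cite{ABC,DB,Iv,K,O,PV,V}.

For $0\le u_0\in L^1(\RR^N)$ there is a unique local solution $u(t)=S(t)u_0$ in $C([0,\infty);L^1)$ which is bounded and has $\nabla u^m\in L^p$ on every strip $\{t>\tau\}$, $\tau>0$. On these strips $\partial_tu^{(m+1)/2}\in L^2$. The semigroup $S(t)$ conserves the mass and satisfies
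\begin{equation}\label{semi}
\int(S(t)u_0-S(t)v_0)_+\le\int(u_0-v_0)_+,\qquad
\|S(t)u_0\|_\infty\le C\|u_0\|_1^{\alpha p/N}t^{-\alpha}.
\end{equation}
If the equations for $u$ and $v$ have integrable source terms $g$ and $\tilde g$, the first inequality holds with $\iint_{\{u>v\}}(g-\tilde g)$ added on the right, and the mass of $u$ changes by $\iint g$. For $\gamma\ge0$, bounded entire solutions of \eqref{KPP} are uniformly H\"older continuous. For $\gamma>0$, compactly supported data give compactly supported solutions, and such a solution stays below any local solution that starts above it.

A \emph{solution of finite mass} is a function $u\ge0$ with $u(t)\in L^1(\RR^N)$ and $u(t)=S(t-\tau)u(\tau)$ for all $0<\tau<t$. Equivalently, it is a local solution in $C((0,\infty);L^1)$ which is bounded and has $\nabla u^m\in L^p$ on the strips $\{t>\tau\}$. Nothing is assumed at $t=0$. A solution has \emph{initial trace} $\mu$ if $\int u(t)\psi\to\int\psi\,d\mu$ as $t\to0$ for all $\psi\in C_c(\RR^N)$.

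\paragraph{Scaling properties.} If $u$ solves \eqref{DNL}, so does
\begin{equation}\label{scal}
u_\lambda(x,t):=\lambda u(x,\lambda^\gamma t),\qquad\lambda>0 .
\end{equation}
This is the transformation that relates $B_M$ to $B_1$. It multiplies the initial trace by $\lambda$ and does not move it. The length that corresponds to the time $t$ and the height $u$ is
\[
r[u](x,t):=\big(t\,u(x,t)^\gamma\big)^{1/p}.
\]

\subsection{Main results and organization of the paper}
Sections \ref{est} to \ref{uni} are devoted to equation \eqref{DNL}. The main result is the following.

\begin{thm}\label{main}
Let $N\ge1$, $m>0$ and $p>1$ satisfy \eqref{range}. Every solution of finite mass has a finite measure as initial trace. Every finite measure $\mu$ is the initial trace of exactly one solution of finite mass, which we call $U_\mu$. Moreover, for all $t>0$:

\noindent (i) $\int(U_\mu(t)-U_\nu(t))_+\,dx\le(\mu-\nu)_+(\RR^N)$;

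\noindent (ii) if $\mu_k\to\mu$ narrowly, then $U_{\mu_k}(t)\to U_\mu(t)$ in $L^1(\RR^N)$.
\end{thm}

The theorem includes the $p$-Laplacian for all $p>2N/(N+1)$ and Trudinger's equation ($\gamma=0$) for all $p>1$. The new point is uniqueness; the other statements follow from it by compactness and comparison.

The idea of the proof is as follows. Let $u$ and $v$ have the same trace. For each $\lambda$, the integral of $(u-v_\lambda)_+$ is bounded and nonincreasing in time. Hence the amount that it loses between $t$ and $2t$ tends to zero as $t\to0$. In Section \ref{sep} we average this loss over $\lambda$. We find that a smoothed indicator function of $\{u>v\}$ has small gradient at the scale $r[u]$. In Section \ref{tra} we show that a test function with this property can be carried back to $t=0$, where it gives the same mass to both solutions. So $\{u>v\}$ must be empty. Section \ref{est} contains the estimates needed in both steps.

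Averaging $L^1$ inequalities over a family of solutions is in the spirit of the adapted entropies of \cite{AP}. The monotonicity of the family \eqref{scal} is due to B\'enilan and Crandall \cite{BC}. In the fast case we also use a logarithmic cut-off as in Moser \cite{M}. If in addition $p>2$, we need the integrability of a negative power of the gradient, an idea of Damascelli and Sciunzi \cite{DS}.

In Section \ref{uni} we also treat solutions of arbitrary growth.

\begin{thm}\label{widder}
Let $\gamma>0$ and let $u,v$ be local solutions of \eqref{DNL} in $\RR^N\times(0,T)$ with the same Radon measure as initial trace. Then $u(t)-v(t)\to0$ in $L^1_{loc}(\RR^N)$ as $t\to0$. If $m=1$, then $u\equiv v$.
\end{thm}

Thus every measure with the property \eqref{growth} is the trace of a unique nonnegative solution of $\partial_tu=\Delta_pu$, $p>2$, and there are no other nonnegative solutions.

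In Section \ref{ent} we return to \eqref{KPP}. An \emph{entire solution with finite population} is a local solution $0\le u\le1$ in $\RR^N\times\RR$, with $u\in C(\RR;L^1(\RR^N))$ and $\nabla u^m\in L^p$ on bounded time intervals.

\begin{thm}\label{entire}
Let $f$ satisfy \eqref{f}.

\noindent (i) Let $\gamma>0$. For every entire solution $u$ with finite population, the narrow limit
\[
\mu=\lim_{t\to-\infty}e^{-t}u(\cdot,t)
\]
exists. The map $u\mapsto\mu$ is a bijection from these solutions onto the finite measures. Moreover, $e^{-t}u(t)-U_\mu(e^{\gamma t}/\gamma)\to0$ in $L^1$ as $t\to-\infty$. If $\tilde u$ corresponds to $\tilde\mu$, then
\begin{equation}\label{contrK}
\int(u(t)-\tilde u(t))_+\,dx\le e^t(\mu-\tilde\mu)_+(\RR^N)\quad\text{for all }t\in\RR .
\end{equation}
(ii) If $\gamma=0$, the only entire solution with finite population is $u\equiv0$.
\end{thm}

Section \ref{app} is an appendix with the proof of a differential Harnack inequality. Section \ref{com} lists the questions that we leave open.

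\section{Pointwise estimates and initial traces}\label{est}
In this section $u$ is a solution of finite mass $M$. Up to Section \ref{uni}, the constants $C$ and $c$ depend only on $m,p,N$, unless a subscript shows otherwise. We put
\[
I[u]:=(p')^p|\nabla u^{m/p'}|^p,
\]
which equals $|\nabla u^m|^p/u^m$ where $u>0$.

\begin{lem}\label{AB}
The derivative $\partial_tu$ is integrable on $\RR^N\times(\tau,T)$ for $0<\tau<T<\infty$, and
\begin{equation}\label{ab}
\partial_tu\ge\frac1mI[u]-\frac{\alpha u}t\quad\text{a.e.}
\end{equation}
In particular $t^\alpha u(x,t)$ is nondecreasing in $t$, and for a.e.\ $t$
\begin{equation}\label{fisher}
\int|\partial_tu|\,dx\le\frac{2\alpha M}t,\qquad\int I[u]\,dx\le\frac{m\alpha M}t .
\end{equation}
\end{lem}

Inequality \eqref{ab} is of the type discovered by Aronson and B\'enilan \cite{ArB} and by Li and Yau \cite{LY}, and extended to $p\neq2$ by Esteban and V\'azquez \cite{EV1,EV2}. We do not claim it as new. Since we need the exact constant, we prove it in Section \ref{app}.

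\medskip\noindent\emph{Proof.} Section \ref{app} gives \eqref{ab} in distributions for $S(t)u_0$ with $u_0\in C_c^\infty$. It extends to $u_0\in L^1$ by \eqref{semi} and lower semicontinuity. We apply it with $u_0=u(\tau)$ and let $\tau\to0$.

It follows that $t\mapsto t^\alpha u(x,t)$ is continuous and nondecreasing. For a.e.\ $x$ it is locally absolutely continuous where it is positive, because $\partial_tu^{(m+1)/2}\in L^2$. Hence it is locally absolutely continuous on $(0,\infty)$. Conservation of mass now shows that $\partial_tu$ is integrable and that $\int\partial_tu\,dx=0$ for a.e.\ $t$. Integrating \eqref{ab} gives \eqref{fisher}. $\Box$

\begin{lem}\label{harnack}
For every $\eta\in(0,1/2]$ there is $\theta=\theta_\eta\in(0,1)$ such that
\[
u(y,s)\ge2^{-1-\alpha}u(x,t)\quad\text{if }u(x,t)>0,\ \ |y-x|\le\theta\,r[u](x,t),\ \ (1+\eta)t\le s\le2t .
\]
If $\gamma\le0$ and $M>0$, then $u>0$ everywhere.
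\end{lem}
\emph{Proof.} Let $b=\gamma/(p-1)$. Define the pressure by $\Pi(u)=mu^b/b$ if $b\ne0$ and $\Pi(u)=m\log u$ if $b=0$. Where $u>0$, inequality \eqref{ab} says that $h=\Pi(t^\alpha u)$ satisfies
\[
\partial_th\ge t^{-\alpha\gamma}|\nabla h|^p .
\]
For $\delta>0$, the function $\max\{h,\Pi(\delta)\}$ satisfies this inequality a.e.\ in the whole space. We take $t^{1-\alpha\gamma}$ as the new time, mollify (the right side is convex in $\nabla h$), and integrate along a segment. For $s>t$ we get
\[
\max\{h(y,s),\Pi(\delta)\}\ge h(x,t)-C|x-y|^{p'}\big(s^{1-\alpha\gamma}-t^{1-\alpha\gamma}\big)^{-\frac1{p-1}} .
\]
Put $k=t^\alpha u(x,t)$. Under the assumptions of the lemma the last term is at most $C\theta^{p'}\eta^{-1/(p-1)}k^b$. For small $\theta$ this is less than $\Pi(k)-\Pi(k/2)=ck^b$. Taking $\delta<k/2$ gives $s^\alpha u(y,s)\ge k/2$. If $\gamma\le0$, then $\Pi(0^+)=-\infty$, and the same inequality gives positivity. $\Box$

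\begin{lem}\label{mono}
The function $\lambda\mapsto u_\lambda(x,t)$ is nondecreasing. If $\gamma<0$ and $M>0$, then
\[
|\partial_tu|\le Cu/t,\qquad|\nabla u|\le Cu/r[u],\qquad|\nabla r[u]|\le C .
\]
\end{lem}
\emph{Proof.} For $\lambda>1$, comparison gives $\lambda u(x,\tau+\lambda^\gamma t)\ge u(x,\tau+t)$. Letting $\tau\to0$ we get $u_\lambda\ge u$, and monotonicity follows because $(u_\lambda)_{\lambda'}=u_{\lambda\lambda'}$. Hence $u+\gamma t\,\partial_tu\ge0$. If $\gamma<0$, this and \eqref{ab} give $|\partial_tu|+I[u]\le Cu/t$. The bound on $I[u]$ is the stated bound on $\nabla u$, which implies the one on $\nabla r[u]$. $\Box$

\paragraph{The flux and the initial trace.} By H\"older's inequality and \eqref{fisher}, for a.e.\ $t$ and every $\psi$,
\begin{equation}\label{flux}
\int|\nabla u^m|^{p-1}|\nabla\psi|\le C\Big(\frac Mt\Big)^{1/p'}\Big(\int u^{\gamma+1}|\nabla\psi|^p\Big)^{1/p}.
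\end{equation}
Set $\kappa_0=\min\{1,1-\alpha\gamma\}$ and $\kappa_1=\min\{1,1+N\gamma/p\}$, both positive. Suppose that $\psi$ is supported in $B_{2R}$ and $|\nabla\psi|\le2/R$. Then the right side of \eqref{flux} is at most $C_MR^{-\kappa_1}t^{\kappa_0/p-1}$. This follows from the $L^\infty$ bound in \eqref{semi} if $\gamma\ge0$, and from H\"older's inequality if $\gamma<0$. Hence
\begin{equation}\label{weakcont}
\Big|\int\psi\,u(t)-\int\psi\,u(\tau)\Big|\le C_MR^{-\kappa_1}t^{\kappa_0/p},\qquad0<\tau<t .
\end{equation}
So $u$ has an initial trace $\mu$. Taking for $\psi$ a cut-off function of $B_R$, we see that the family $u(t)$, $t\le1$, is tight. Therefore $u(t)\to\mu$ narrowly and $\mu(\RR^N)=M$. The same cut-off functions show that, for a.e.\ $t$,
\begin{equation}\label{parts}
\int\psi\,\partial_tu=-\int A(\nabla u^m)\cdot\nabla\psi
\end{equation}
for every bounded $\psi\in W^{1,p}_{loc}$ for which the last integral converges absolutely.

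\medskip
The next lemma is needed only when the diffusion is fast and $p>2$.

\begin{lem}\label{inverse}
Let $\gamma<0$, $p>2$ and $M>0$. Put
\[
g:=r[u]\,\frac{|\nabla u^m|}{u^m},\qquad E:=\Big\{(x,s):\ s\,\partial_su\ge\frac u{2|\gamma|}\Big\}.
\]
Then $\int_t^{2t}\!\int\mathbf 1_E\,u\,g^{2-p}\,dx\,ds\le CMt$ for all $t>0$.
\end{lem}
\emph{Proof.} Fix $(x_0,t)$ and let $r_0=r[u](x_0,t)$. The function $\tilde u(y,s)=u(x_0+r_0y,ts)/u(x_0,t)$ is a solution. By Lemma \ref{mono} there is a small $c_1>0$ such that $\tilde u$, $1/\tilde u$, $\nabla\tilde u$ and $\partial_s\tilde u$ are bounded by $C$ in $B_{3c_1}\times[1/2,3]$.

Let $w=\tilde u^m$, and let $D_hw=w(\cdot+h)-w$ for small $h\in\RR^N$. Then $D_h\tilde u=kD_hw$ with $|k|+|\partial_sk|\le C$. We test the equation for $D_h\tilde u$ with $\zeta^2D_hw$, where $\zeta$ is a cut-off function supported in $B_{2c_1}\times(1/2,3)$ and equal to $1$ on $B_{c_1}\times[1,2]$. After an integration by parts in $s$, the term with the time derivative is $O(|h|^2)$. Since $p>2$ and $\nabla w$ is bounded, $|D_hA(\nabla w)|^2\le CD_hA(\nabla w)\cdot D_h\nabla w$. Young's inequality then gives
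\[
\iint\zeta^2D_hA(\nabla w)\cdot D_h\nabla w\le C|h|^2 .
\]
Therefore $Z=|\nabla w|^{(p-2)/2}\nabla w$ has $\|\nabla Z\|_{L^2(B_{c_1}\times(1,2))}\le C$. As $A(\nabla w)=|Z|^{1-2/p}Z$, the equation yields
\[
|\partial_s\tilde u|\le C|\nabla w|^{(p-2)/2}|\nabla Z| .
\]
On the rescaled set $E$ the left side is at least $c$, so $|\nabla w|^{2-p}\le C|\nabla Z|^2$ there. In the original variables,
\[
r_0^{-N}\int_t^{2t}\!\int_{B_{c_1r_0}(x_0)}\mathbf 1_E\,g^{2-p}\,dx\,ds\le Ct .
\]
We multiply by $u(x_0,t)$ and integrate in $x_0$. The functions $u$ and $r[u]$ vary by at most a fixed factor on each of these cylinders, so Fubini's theorem gives the result. $\Box$

\section{Test functions with small gradient}\label{tra}
In this section and the next, $u$ and $v$ are solutions with masses at most $M$, and
\[
W:=\max\{u,v\}.
\]

\begin{prop}\label{transport}
Suppose that the initial traces of $u$ and $v$ satisfy $\mu\le\nu$. For every $\eta\in(0,1/2]$ there is a constant $C_\eta$ with the following property. If $t>0$, $(1+\eta)t\le s\le(1+2\eta)t$, and $\varphi\in W^{1,1}_{loc}(\RR^N)$ satisfies $0\le\varphi\le1$, then
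\[
\int\varphi\,(u(s)-v(s))\,dx\le CM\eta+C_\eta\,\mathcal E,\qquad
\mathcal E:=t^{1/p}\int W(s)^{1+\gamma/p}|\nabla\varphi|\,dx .
\]
\end{prop}
\emph{Proof.} We may assume $u\not\equiv0$, and then $v\not\equiv0$. Let $w=W(\cdot,t)$ and $r=(tw^\gamma)^{1/p}$. The function $\varphi$ is too rough to be integrated against $\mu$, so we first smooth it at the scale $r$.

\emph{Step 1. The smoothing radius.} We claim that there are $\theta\in(0,1)$, depending on $\eta$, and a $1$-Lipschitz function $\rho\ge0$ such that
\begin{equation}\label{rho}
\rho\ge\theta r,\qquad w(x)\rho(x)\le Ct^{1/p}W(y,s)^{1+\gamma/p}\quad\text{if }|y-x|\le\rho(x).
\end{equation}
Note that $1+\gamma/p>0$.

If $\gamma\le0$, then $r=\min\{r[u],r[v]\}$ is constant or Lipschitz, by Lemma \ref{mono}. We take $\rho=\theta r$ with $\theta$ small. Then \eqref{rho} follows from Lemma \ref{harnack}, applied to the solution that is larger at $(x,t)$.

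If $\gamma>0$, we take $\theta$ from Lemma \ref{harnack} and define
\[
\rho(x):=\sup_{x'}\big(\theta r(x')-|x-x'|\big)_+ .
\]
When $\rho(x)>0$ the supremum is attained at some $x'$. Then $\theta r(x')\ge\rho(x)\ge\theta r(x)$, so $w(x')\ge w(x)$. Also $|y-x|\le\rho(x)$ implies $|y-x'|\le\theta r(x')$, and hence $W(y,s)\ge cw(x')$. Since $w(x)\rho(x)\le w(x')r(x')$, we get \eqref{rho}.

\emph{Step 2. A Lipschitz test function.} Let $k\in C_c^\infty(B_{1/2})$ be a probability density and put
\[
\tilde\varphi(x):=\int\varphi(x+\rho(x)z)k(z)\,dz .
\]
On $\{\rho>0\}$ this function is locally Lipschitz. Differentiating the kernel gives $\rho|\nabla\tilde\varphi|\le C$. Differentiating $\varphi$ gives, a.e.\ on this set,
\[
|\nabla\tilde\varphi(x)|\le2\int|\nabla\varphi|(x+\rho z)\,k\,dz,\qquad
|\tilde\varphi(x)-\varphi(x)|\le\rho\int_0^1\!\!\int|\nabla\varphi|(x+\sigma\rho z)\,k\,dz\,d\sigma .
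\]
Each map $x\mapsto x+\sigma\rho(x)z$ has a $2$-Lipschitz inverse. Changing variables and using \eqref{rho}, we obtain
\[
\int w\rho|\nabla\tilde\varphi|+\int w|\tilde\varphi-\varphi|\le C\mathcal E .
\]
For $\rho_0>0$ let $\psi:=\tilde\varphi\,\min\{1,(\rho/\rho_0-1)_+\}$. This function is Lipschitz in $\RR^N$ and $0\le\psi\le1$. With $K=C/\theta$ it satisfies
\begin{equation}\label{psi}
r|\nabla\psi|\le K,\qquad\int wr|\nabla\psi|+\int w|\psi-\varphi|\le K\mathcal E',
\end{equation}
where $\mathcal E':=\mathcal E+\int_{\{\rho<2\rho_0\}}w$. Since $\rho>0$ wherever $w>0$, we have $\mathcal E'\to\mathcal E$ as $\rho_0\to0$.

\emph{Step 3. Going back to the initial time.} By \eqref{flux}, \eqref{parts} and narrow convergence,
\[
\Big|\int\psi\,u(t)-\int\psi\,d\mu\Big|\le CM^{1/p'}\int_0^tJ(\tau)^{1/p}\frac{d\tau}\tau,\qquad
J(\tau):=\tau\int u(\tau)^{\gamma+1}|\nabla\psi|^p .
\]
By Lemma \ref{AB}, $u(\tau)\le(t/\tau)^\alpha w$. The first inequality in \eqref{psi} gives
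\begin{equation}\label{J1}
J(\tau)\le K^p\,\frac\tau t\int_{\{w>0\}}u(\tau)^{1+\gamma}w^{-\gamma}\le2K^pM(\tau/t)^{\kappa_0}.
\end{equation}
Here we use $u(\tau)^\gamma\le(t/\tau)^{\alpha\gamma}w^\gamma$ if $\gamma\ge0$, and H\"older's inequality if $-1<\gamma<0$. The two inequalities in \eqref{psi} together give
\begin{equation}\label{J2}
J(\tau)\le(t/\tau)^{\alpha(\gamma+1)}\int w\,(r|\nabla\psi|)^p\le(t/\tau)^{\alpha(\gamma+1)}K^p\mathcal E' .
\end{equation}
By \eqref{J1} there is $\tau_\eta\in(0,1)$, depending only on $\eta,m,p,N$, such that the interval $(0,\tau_\eta t)$ contributes at most $M\eta$. By \eqref{J2} the remaining interval contributes at most $C_\eta M^{1/p'}(\mathcal E')^{1/p}$, which is bounded by $M\eta+C_\eta\mathcal E'$ with a larger $C_\eta$. The same estimates hold for $v$. Since $\int\psi\,d\mu\le\int\psi\,d\nu$, we conclude that
\[
\int\psi\,(u(t)-v(t))\le4M\eta+C_\eta\mathcal E' .
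\]
Replacing $\psi$ by $\varphi$ costs at most $K\mathcal E'$, by \eqref{psi}. Replacing $t$ by $s$ costs at most $CM\eta$, by \eqref{fisher}. Finally we let $\rho_0\to0$. $\Box$

\section{Separation of the solutions at small times}\label{sep}
We now construct the test function. Let $h_\delta(z)=\min\{1,z_+/\delta\}$. For $\lambda\in[1,2]$ and $\sigma\in[0,1]$ put
\[
F=F_{\lambda,\sigma}:=u^m-(1+\sigma)v_\lambda^m .
\]
For $0<\eps<1/2$ let $L=\log(1/\eps)$, so that $d\sigma/(L\sigma)$ is a probability measure on $(\eps^2,\eps)$. Define
\begin{equation}\label{Phi}
\Phi_{\eps,\delta}:=\int_1^2\!\int_{\eps^2}^{\eps}h_\delta(F_{\lambda,\sigma})\,\frac{d\sigma}{L\sigma}\,d\lambda .
\end{equation}
This function takes values in $[0,1]$. It vanishes where $u\le v$, because $v_\lambda\ge v$. The average in $\sigma$ is needed only for fast diffusion.

\begin{prop}\label{separation}
For any two solutions of finite mass,
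\[
\lim_{\eps\to0}\ \limsup_{t\to0}\ \limsup_{\delta\to0}\ t^{-1/p'}\int_t^{2t}\!\int W^{1+\gamma/p}|\nabla\Phi_{\eps,\delta}|\,dx\,ds=0 .
\]
\end{prop}
\emph{Proof.} We may assume $v\not\equiv0$ when $\gamma<0$: otherwise $F=u^m$, and the quantity above is at most $CM^{1/p'}(\int_t^{2t}\!\int_{\{u^m<\delta\}}I[u])^{1/p}$, which tends to $0$ with $\delta$. Write
\[
\xi=\nabla u^m,\qquad\zeta=(1+\sigma)\nabla v_\lambda^m,\qquad
\mathcal D=(A(\xi)-A(\zeta))\cdot(\xi-\zeta),\qquad B=t^{-1/p'}u^{1+\gamma/p}.
\]
Note that $B^{p'}=u^{m+1}/t$, and that $W=u$ wherever $h_\delta'(F)\ne0$. So the quantity to be estimated is at most
\begin{equation}\label{target}
\int_1^2\!\int_{\eps^2}^{\eps}\!\int_t^{2t}\!\int h_\delta'(F)\,|\xi-\zeta|\,B\;dx\,ds\,\frac{d\sigma}{L\sigma}\,d\lambda .
\end{equation}

\emph{Step 1. The dissipation is small.} Let
\begin{equation}\label{excess}
e_\lambda(t):=\int(u(t)-v_\lambda(t))_+\,dx,\qquad d_\lambda(t):=e_\lambda(t)-e_\lambda(2t).
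\end{equation}
By \eqref{semi}, $e_\lambda$ is nonincreasing, and it is bounded by $M$. Hence $d_\lambda\ge0$, and dominated convergence gives
\begin{equation}\label{dsmall}
\int_1^2d_\lambda(t)\,d\lambda\to0\quad\text{as }t\to0 .
\end{equation}
We use $h_\delta(F)$ as test function in \eqref{parts}, for $u$ and for $v_\lambda$. This gives
\[
\int_t^{2t}\!\int h_\delta'(F)\,\mathcal D=-\int_t^{2t}\!\int h_\delta(F)\big(\partial_su-(1+\sigma)^{p-1}\partial_sv_\lambda\big).
\]
By \eqref{fisher} the right side is bounded by $CM$. As $\delta\to0$, $h_\delta(F)$ tends to the indicator function of $\{u>\tilde v\}$, where $\tilde v=(1+\sigma)^{1/m}v_\lambda$. The last bracket differs from $\partial_s(u-\tilde v)$ by at most $C\sigma|\partial_sv_\lambda|$, and $\int(u-\tilde v)_+$ differs from $e_\lambda$ by at most $CM\sigma$. Therefore
\begin{equation}\label{diss}
\lim_{\delta\to0}\int_t^{2t}\!\int h_\delta'(F)\,\mathcal D\le d_\lambda(t)+CM\sigma .
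\end{equation}
The uniform bound allows us to take this limit under the integrals in $\lambda$ and $\sigma$.

\emph{Step 2. Two elementary inequalities.} Recall that $\mathcal D\ge c(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|^2$. For every $\beta>0$, Cauchy's inequality gives
\begin{equation}\label{el1}
|\xi-\zeta|B\le\frac C\beta\mathcal D+\beta B^2(|\xi|+|\zeta|)^{2-p}.
\end{equation}
For $0<\beta<1$ we also have
\begin{equation}\label{el2}
|\xi-\zeta|B\le C_\beta\mathcal D+\beta\Sigma,\qquad\Sigma:=|\xi|^p+B^{p'} .
\end{equation}
Indeed, this is clear if $|\xi-\zeta|\le\beta\Sigma^{1/p}$. Otherwise $|\xi|+|\zeta|$ is comparable with $|\xi-\zeta|$ and $B\le C_\beta|\xi-\zeta|^{p-1}$, so the left side is at most $C_\beta\mathcal D$.

\emph{Step 3. Points where the family $v_\lambda$ is strictly increasing.} Let $\kappa=\min\{1/2,1-\alpha\gamma\}$. Let $\mathcal G$ be the set of $(x,s,\lambda)$ such that
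\[
u^m<2\delta\qquad\text{or}\qquad\lambda\,\partial_\lambda v_\lambda\ge\kappa v_\lambda .
\]
We claim that, for every $\sigma$ and a.e.\ $(x,s)$ with $u>0$,
\begin{equation}\label{transv}
\int_1^2\mathbf 1_{\mathcal G}\,h_\delta'(F)\,d\lambda\le\frac C{u^m}.
\end{equation}
If $u^m<2\delta$, this follows from $h_\delta'\le1/\delta$. If $u^m\ge2\delta$, then $(1+\sigma)v_\lambda^m\ge u^m/2$ whenever $h'_\delta(F)\ne0$, and so $-\partial_\lambda F\ge cu^m$ at such points of $\mathcal G$. Since $F$ is monotone in $\lambda$, we have $\int h_\delta'(F)(-\partial_\lambda F)\,d\lambda\le1$. This proves \eqref{transv}.

We apply \eqref{el2} on $\mathcal G$. The function $\Sigma$ does not depend on $\lambda$ or $\sigma$, and $\Sigma/u^m=I[u]+u/t$. By \eqref{diss}, \eqref{transv} and \eqref{fisher}, the contribution of $\mathcal G$ to \eqref{target} is, in the limit $\delta\to0$, at most
\begin{equation}\label{good}
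C_\beta\Big(\int_1^2d_\lambda(t)\,d\lambda+M\eps\Big)+C\beta M .
\end{equation}

\emph{Step 4. The remaining points.} We have $\lambda\,\partial_\lambda v_\lambda=v_\lambda+\gamma s\,\partial_sv_\lambda$. If $\gamma\ge0$, this is at least $(1-\alpha\gamma)v_\lambda$ by \eqref{ab}, so the complement of $\mathcal G$ is a null set.

Let $\gamma<0$. At the points outside $\mathcal G$ where $h_\delta'(F)\ne0$, we have
\begin{equation}\label{bad}
v_\lambda^m\le u^m\le4v_\lambda^m,\qquad s\,\partial_sv_\lambda\ge\frac{v_\lambda}{2|\gamma|}.
\end{equation}
We use \eqref{el1} with $\beta=\sigma\sqrt L$. By \eqref{diss}, its first term contributes, in the limit $\delta\to0$, at most
\begin{equation}\label{bad1}
\frac C{\eps^2\sqrt L}\int_1^2d_\lambda(t)\,d\lambda+\frac{CM}{\sqrt L}.
\end{equation}
To treat the second term we show that, at the points \eqref{bad},
\[
B^2(|\xi|+|\zeta|)^{2-p}\le v_\lambda^m\,R_\lambda,\qquad\text{where}\quad\int_t^{2t}\!\int R_\lambda\le CM
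\]
and $R_\lambda$ does not depend on $\sigma$. If $p\le2$, Young's inequality bounds the left side by $C(B^{p'}+|\xi|^p+|\zeta|^p)$. We take $R_\lambda=C(u/t+I[u]+I[v_\lambda])$ and use \eqref{fisher}. If $p>2$, the left side is at most $B^2|\zeta|^{2-p}$. Let $g$ and $E$ be as in Lemma \ref{inverse} for the solution $v_\lambda$. By \eqref{bad} the point lies in $E$, and $|\zeta|^p$ is comparable with $g^pB^{p'}$. Hence $B^2|\zeta|^{2-p}\le CB^{p'}g^{2-p}$, and we take $R_\lambda=C\,\mathbf 1_E\,v_\lambda g^{2-p}/t$.

Now $\sigma\sqrt L\cdot d\sigma/(L\sigma)=d\sigma/\sqrt L$ and $\int h_\delta'(F)\,d\sigma\le v_\lambda^{-m}$. So the second term contributes at most $CM/\sqrt L$.

We add this to \eqref{good} and \eqref{bad1}, and let $t\to0$ using \eqref{dsmall}. What remains is $C_\beta M\eps+C\beta M+CM/\sqrt L$. We let $\eps\to0$ and then $\beta\to0$. $\Box$

\section{Uniqueness with measure data}\label{uni}
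\paragraph{Proof of Theorem \ref{main}.} The existence of the trace was shown in Section \ref{est}.

\emph{Step 1. Comparison and uniqueness.} Let $u,v$ be solutions of finite mass with traces $\mu\le\nu$. We prove that $u\le v$. Fix $\eta\in(0,1/2]$. We apply Proposition \ref{transport} with $\varphi=\Phi_{\eps,\delta}(\cdot,s)$ and average over $s\in[(1+\eta)t,(1+2\eta)t]$:
\begin{equation}\label{final}
\frac1{\eta t}\int_{(1+\eta)t}^{(1+2\eta)t}\!\int\Phi_{\eps,\delta}\,(u-v)\le CM\eta+\frac{C_\eta}\eta\,t^{-1/p'}\int_t^{2t}\!\int W^{1+\gamma/p}|\nabla\Phi_{\eps,\delta}| .
\end{equation}
Since $v\le v_\lambda$, we have
\[
h_\delta(F)(u-v)\ge h_\delta(F)\big(u-(1+\sigma)^{1/m}v_\lambda\big)_+ .
\]
By monotone convergence, the limit as $\delta\to0$ of the left side of \eqref{final} is therefore at least $\int_1^2e_\lambda(2t)\,d\lambda-CM\eps$, where $e_\lambda$ is defined in \eqref{excess}. We let $\delta\to0$, then $t\to0$, then $\eps\to0$. Proposition \ref{separation} gives
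\[
\int_1^2e_\lambda(0^+)\,d\lambda\le CM\eta .
\]
Since $\eta$ is arbitrary and $e_\lambda$ is nonincreasing in time, $e_\lambda\equiv0$ for a.e.\ $\lambda\in(1,2)$. That is, $u\le v_\lambda$ for these $\lambda$. Letting $\lambda\to1$ we get $u\le v$. If $\mu=\nu$ we can exchange the two solutions, so $u\equiv v$.

\emph{Step 2. Existence and continuity.} Let $u_k$ be solutions of finite mass whose traces $\mu_k$ converge narrowly to $\mu$. Fix $t>0$. By \eqref{semi}, \eqref{fisher} and \eqref{weakcont}, the functions $u_k(t)$ are uniformly bounded and tight, and $\nabla u_k(t)^{m/p'}$ is bounded in $L^p$. So they form a relatively compact subset of $L^1$. By a diagonal argument and \eqref{semi}, a subsequence converges in $L^1$, at every $t>0$, to a solution of finite mass. By \eqref{weakcont} its trace is $\mu$.

Taking for $\mu_k$ mollifications of $\mu$, and $u_k=S(t)\mu_k$, we obtain existence. In general the limit is $U_\mu$ by Step 1, so the whole sequence converges. This proves (ii).

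\emph{Step 3. Contraction.} Let $\omega=\nu+(\mu-\nu)_+$. By Step 1, $U_\omega\ge\max\{U_\mu,U_\nu\}$. Hence
\[
\int(U_\mu-U_\nu)_+\le\int(U_\omega-U_\nu)=(\mu-\nu)_+(\RR^N).\qquad\Box
\]

\paragraph{Proof of Theorem \ref{widder}.} Let $\mu$ be the common trace and let $\chi\in C_c(\RR^N)$, $0\le\chi\le1$. By comparison, $S(t)(\chi u(\tau))\le u(t+\tau)$. As $\tau\to0$, $\chi u(\tau)\to\chi\mu$ narrowly. Theorem \ref{main}(ii) then gives $U_{\chi\mu}\le u$.

Given a ball $B_R$, choose $0\le\psi\in C_c(\RR^N)$ with $\psi=1$ on $B_R$, and take $\chi=1$ on the support of $\psi$. Then
\[
\int_{B_R}|u(t)-U_{\chi\mu}(t)|\le\int\psi\,\big(u(t)-U_{\chi\mu}(t)\big)\to0\quad\text{as }t\to0 .
\]
The same holds for $v$, with the same function $U_{\chi\mu}$. This proves the first statement. If $m=1$, then $p>2$, and the last part of Theorem \ref{DH} gives $u\equiv v$. $\Box$

\section{Entire solutions of the Fisher-KPP equation}\label{ent}
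\paragraph{Proof of Theorem \ref{entire}.} Let $u$ be an entire solution with finite population. In this proof the constants may depend on $f$ and on the solution. Put
\[
w(x,\tau):=e^{-t}u(x,t),\qquad n(t):=e^{-t}\int u(t)\,dx,
\]
where $\tau=e^{\gamma t}/\gamma$ if $\gamma>0$ and $\tau=t$ if $\gamma=0$. Then $w$ solves \eqref{DNL} with the nonpositive source term $-e^{-(1+\gamma)t}(u-f(u))$. Consequently, for $\tau_0<\tau$,
\begin{equation}\label{sub}
w(\tau)\le S(\tau-\tau_0)w(\tau_0),\qquad-n'(t)=e^{-t}\int(u-f(u))\,dx\ge0 .
\end{equation}

\emph{Step 1. The limit $n(-\infty)$ is finite.} The derivative of $\int u(t)$ is $\int f(u)\ge0$, so $f(u)$ is integrable on $\RR^N\times(-\infty,0)$. By uniform continuity, $\sup_xf(u(x,t))\to0$ as $t\to-\infty$. Each $u(\cdot,t)$ is continuous and tends to $0$ at infinity, so it takes all the values between $0$ and its maximum. Since $f>0$ in $(0,1)$, it follows that $\|u(t)\|_\infty\to0$.

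For very negative $t$ we then have $f(u)\ge u/2$, and so $\int u(t)\le Ce^{t/2}$. By \eqref{sub} and \eqref{semi}, used on time intervals of length one,
\[
\|u(t)\|_\infty\le C\|u(t-1)\|_1^{\alpha p/N}\le Ce^{\alpha pt/(2N)} .
\]
By \eqref{f} and \eqref{sub}, $0\le-n'\le C\|u\|_\infty^\vartheta\,n$. The coefficient is integrable at $-\infty$, so $n(-\infty)<\infty$.

\emph{Step 2. The case $\gamma=0$.} By \eqref{sub} and \eqref{semi},
\[
w(\tau)\le Cn(-\infty)^{\alpha p/N}(\tau-\tau_0)^{-\alpha}.
\]
Letting $\tau_0\to-\infty$ we get $u\equiv0$. From now on $\gamma>0$.

\emph{Step 3. The measure determines the solution.} By \eqref{sub}, the functions $S(\tau-\tau_0)w(\tau_0)$ increase as $\tau_0$ decreases to $0$. Their masses tend to $n(-\infty)$. So they converge in $L^1$ to a solution of finite mass of \eqref{DNL}. By Theorem \ref{main} this solution is $U_\mu$, where $\mu$ is its trace. We have $w\le U_\mu$ and
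\[
\|U_\mu(\tau)-w(\tau)\|_1=n(-\infty)-n(t)\to0\quad\text{as }t\to-\infty .
\]
In particular $e^{-t}u(t)\to\mu$ narrowly.

Let $\tilde u$ be another solution, with limit $\tilde\mu$. Since $f'\le1$, the function $e^{-t}\int(u-\tilde u)_+$ is nonincreasing. Its limit at $-\infty$ is the limit of $\int(U_\mu(\tau)-U_{\tilde\mu}(\tau))_+$ as $\tau\to0$. By Theorem \ref{main}(i) this is at most $(\mu-\tilde\mu)_+(\RR^N)$. This proves \eqref{contrK}, and hence that the map $u\mapsto\mu$ is injective.

\emph{Step 4. Every finite measure occurs.} Given $\mu$, put $V(x,t)=e^tU_\mu(x,e^{\gamma t}/\gamma)$. By \eqref{semi}, $V\le Ce^{(1-\alpha\gamma)t}$. For large $k$ let $u_k$ be the solution of the equation in \eqref{KPP} for $t>-k$ with $u_k(-k)=V(-k)\le1$. By \eqref{sub}, $u_k\le V$, and therefore $u_{k+1}\le u_k$. Moreover,
\[
e^{-t}\|V(t)-u_k(t)\|_1=\int_{-k}^te^{-s}\int(u_k-f(u_k))\,dx\,ds\le Ce^{\vartheta(1-\alpha\gamma)t}.
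\]
The sequence $u_k$ converges in $L^1$, at every time, to an entire solution with finite population. The last estimate shows that its limit measure is $\mu$. $\Box$

\paragraph{Remark.} A translation in time multiplies $\mu$ by a constant. So all the Dirac masses give the same solution up to translations in $x$ and $t$. This solution is radial, by uniqueness, and lies below a rescaled Barenblatt solution. Its support shrinks to a point as $t\to-\infty$, and by \cite{AV} it invades $\RR^N$ with speed $c_*(m,p)$ as $t\to+\infty$.

\section{Appendix: proof of formula (\ref{ab})}\label{app}
Let $0\le u_0\in C_c^\infty(\RR^N)$, and let $b$ and $\Pi$ be as in the proof of Lemma \ref{harnack}. With $\pi=\Pi(u)$, equation \eqref{DNL} reads $\partial_tu=\dv(uA(\nabla\pi))$. For $\eps,\delta>0$ we consider
\[
\partial_tu=\dv(uA_\eps(\nabla\pi)),\qquad u(0)=u_0+\delta,
\]
where $A_\eps(\xi)=\langle\xi\rangle^{p-2}\xi$ and $\langle\xi\rangle=(|\xi|^2+\eps^2)^{1/2}$. The solution stays between $\delta$ and $\delta+\|u_0\|_\infty$, so the equation is nondegenerate. By the classical theory \cite{DB,LSU} the solution is smooth, with bounded derivatives on bounded time intervals. The usual energy estimate and monotonicity argument show that it converges to $S(t)u_0$ in $L^1_{loc}$ as $\eps\to0$ and then $\delta\to0$. Below, the constants may depend on $\delta$ and $u_0$, but not on $\eps$ or $\eta$.

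\emph{Step 1. The equation for the $p$-Laplacian of the pressure.} Write
\[
\xi=\nabla\pi,\quad H=D^2\pi,\quad V=A_\eps(\xi),\quad G=DA_\eps(\xi),\quad Y=G\xi,\quad K=D_\xi Y,\quad a=mu^b,
\]
and $Q=\dv V=\tr(GH)$. The eigenvalues of $G$ are comparable with $\langle\xi\rangle^{p-2}$, and $c\le a\le C$. Since $\partial_t\pi=aQ+V\cdot\xi$ and $\nabla a=b\xi$, we have
\[
\partial_t\xi=a\nabla Q+bQ\xi+H(V+Y),\qquad\partial_tQ=\dv(G\,\partial_t\xi).
\]
Let $\mathcal L=\partial_t-a\dv(G\nabla\,\cdot\,)-(V+(2b+1)Y)\cdot\nabla$. Using $\partial_kQ=\dv(G\nabla\xi_k)$, we find
\begin{equation}\label{LQ}
\mathcal L\xi=bQ\xi-2bHY,\qquad\mathcal LQ=\tr\big(GH(G+K)H\big)+bQ\tr(KH).
\end{equation}
We have $Y=(p-1)V-(p-2)\eps^2\langle\xi\rangle^{p-4}\xi$, and so $K=(p-1)G+O(\eps^2\langle\xi\rangle^{p-4})$. Put $X=G^{1/2}HG^{1/2}$, so that $Q=\tr X$. Then
\begin{equation}\label{LQ2}
\mathcal LQ\ge p|X|^2+\gamma Q^2-C\eps^2\langle\xi\rangle^{-2}|X|^2 .
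\end{equation}

\emph{Step 2. A correction near the critical points.} The last term in \eqref{LQ2} is not small where $|\xi|$ is of order $\eps$ or less. To absorb it, fix $1<q<p$ and let $\Theta(\xi)=\chi(\langle\xi\rangle^q)$. Here $\chi$ is smooth and nondecreasing, $\chi(z)=z$ for $z\le1$, and $\chi$ is constant for $z\ge2$. By \eqref{LQ},
\[
\mathcal L\,\Theta(\xi)=\nabla\Theta\cdot(bQ\xi-2bHY)-a\tr(GH\,D^2\Theta\,H).
\]
The first term is bounded by $C|X|$. Where $\langle\xi\rangle\le1$ we have $D^2\Theta\ge c\langle\xi\rangle^{q-2}\mathrm{Id}$, so the trace is at least $c\langle\xi\rangle^{q-p}|X|^2$. Elsewhere it is $O(|X|^2)$.

Fix a small $\eta>0$ and let $P=Q-\eta\,\Theta(\xi)$. Since $q<p$, for all small $\eps$ we have
\[
C\eps^2\langle\xi\rangle^{-2}\le\eta+c\,\eta\,\langle\xi\rangle^{q-p}\,\mathbf 1_{\{\langle\xi\rangle\le1\}}\quad\text{for all }\xi .
\]
Using also $|X|^2\ge Q^2/N$ and $|P-Q|\le C\eta$, we obtain
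\[
\mathcal LP\ge(p-C\eta)|X|^2+\gamma Q^2-C\eta\ge(\alpha^{-1}-C\eta)P^2-C\eta .
\]

\emph{Step 3. Conclusion.} The maximum principle gives
\[
Q\ge P\ge-\frac{\alpha+C\eta}t-C\sqrt\eta .
\]
Finally, $\partial_tu=uQ+uV\cdot\xi/a$, where $V\cdot\xi\ge|\xi|^p-\eps^p$ and $u|\xi|^p/a=I[u]/m$. We let $\eps\to0$, then $\eta\to0$, then $\delta\to0$. By the lower semicontinuity of $I$, inequality \eqref{ab} holds in distributions for $S(t)u_0$. $\Box$

\section{Comments and open problems}\label{com}
\paragraph{Reaction terms and measure data.} Uniqueness extends to $\partial_tu=\Delta_pu^m+g(u)$, with $g$ Lipschitz on $[0,\infty)$ and $g(0)=0$. Indeed, let $u$ have bounded mass and converge narrowly to $\mu$ as $t\to0$. Then $\|u(t+\tau)-S(t)u(\tau)\|_1\le Ct$, and Theorem \ref{main}(ii) gives $\|u(t)-U_\mu(t)\|_1\le Ct$. Two such solutions are therefore close in $L^1$ as $t\to0$, and Gronwall's lemma shows that they coincide.

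\paragraph{Solutions with infinite mass.} For $\gamma>0$ and $m\ne1$, Theorem \ref{widder} removes the difficulty at $t=0$. To conclude that $u\equiv v$ one also needs the analogue of the last part of Theorem \ref{DH}, which concerns the behaviour as $|x|\to\infty$. We have not proved it here. Likewise, Theorem \ref{entire} says nothing about infinite populations. For these the limit of $e^{-t}u$ is not enough: the finite travelling wave of \cite{AV} has the same local limit as $u\equiv0$.

\paragraph{Signed measures and very fast diffusion.} The proof uses the sign of the solutions in Lemmas \ref{AB} and \ref{mono}, and it uses \eqref{range} in Lemma \ref{AB}. We do not know whether Theorem \ref{main} holds for signed measures, nor what replaces it when $\gamma\le-p/N$.

\noindent\textit{Mathematics Subject Classification.} 35K65, 35K92, 35K57, 35A02, 35B08.

\noindent\textit{Keywords and phrases.} Doubly nonlinear diffusion, initial trace, uniqueness, Fisher-KPP equation, entire solutions.

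\end{document}
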